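\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,stmaryrd}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}
\newenvironment{mat}{\left(\begin{smallmatrix}}{\end{smallmatrix}\right)}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\cInd}{\operatorname{c-Ind}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fM}{\mathfrak{M}}
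\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\wt}{\widetilde}
\newcommand{\tD}{\wt{\mathbf{D}}}
\newcommand{\OX}{\cO\llbracket X\rrbracket}
\newcommand{\GQp}{\mathscr{G}_{\bQ_p}}
\newcommand{\Mod}{\operatorname{Mod}^{\mathrm{fg.adm}}_{\wt{G},\kappa}(\cO)}
\newcommand{\Ban}{\operatorname{Ban}^{\mathrm{fl}}_{\wt{G},\kappa}(E)}

\begin{document}

\title{The image of the metaplectic Montr\'eal functor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be odd. Witthaus proved that Colmez's functor matches the genuine supersingular mod-$p$ representations of the double cover of $\GL_2(\bQ_p)$ with certain four-dimensional Galois representations. We obtain such a bijection for the covers of all degrees $n\mid p-1$, and we extend it to an equivalence of categories. The metaplectic Montr\'eal functor is fully faithful on finitely generated admissible genuine representations with $p$-power torsion coefficients, and on genuine admissible unitary Banach space representations of finite length. Its essential image is generated by an explicit family of potentially crystalline representations of dimension $2n^2$, whose Hodge filtrations are given by Gauss sums.
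\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Colmez's functor for $\GL_2(\bQ_p)$ and its image}
The $p$-adic local Langlands correspondence for $G=\GL_2(\bQ_p)$ was found in stages. Barthel--Livn\'e \cite{BL} and Breuil \cite{Br03} classified the irreducible mod-$p$ representations, and Breuil matched the supersingular ones with the irreducible two-dimensional representations of the absolute Galois group $\GQp$. Berger and Breuil \cite{BB}, following an idea of Colmez, described unitary completions of principal series by means of $(\varphi,\Gamma)$-modules. Colmez's Montr\'eal functor \cite{Col} accounts for both results. Its image was then determined by Pa\v{s}k\={u}nas \cite{Pa13}, Colmez--Dospinescu \cite{CD} and Colmez--Dospinescu--Pa\v{s}k\={u}nas \cite{CDP}. See \cite{DEG} for the present, categorical form of the theory.

\subsection{Motivation and goal}
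The literature on covering groups has reached the first of these stages, for covers of degree two. After work of Peskin \cite{Pes} on $\operatorname{SL}_2$, Witthaus \cite{W1} classified the irreducible genuine mod-$p$ representations of the double cover of $G$. In \cite{W2} he extended Colmez's functor to this group and refined it to a functor $\tD$ with values in \emph{metaplectic $(\varphi,\Gamma)$-modules}, which record the action of the preimage of the center of $G$. His main theorem \cite[Theorem 5.23]{W2} is a bijection from the genuine supersingular representations to those irreducible four-dimensional representations of $\GQp$ which are isomorphic to all their quadratic twists.

This leaves open the covers of higher degree, the reducible representations, and the Banach space representations which motivate \cite{W2}. Our goal is to treat all three.

\subsection{Results}
Let $p$ be odd and let $E/\bQ_p$ be a finite extension with ring of integers $\cO$, uniformizer $\varpi$ and residue field $k$. Let $\wt G$ be Kubota's central extension of $G$ by the group $\mu=\mu_{p-1}$ of roots of unity in $\bQ_p$. Over $\operatorname{SL}_2(\bQ_p)$ this is the universal topological central extension \cite{Moo}. We fix $0<\kappa<p-1$ and say that a representation has \emph{type $\kappa$} if each $\zeta\in\mu$ acts by $\zeta^\kappa$. These are genuine representations of the cover of degree
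\[
n=(p-1)/\gcd(\kappa,p-1),
\]
and the case of \cite{W2} is $\kappa=\frac{p-1}{2}$. Let $\Mod$ be the category of finitely generated admissible smooth representations of type $\kappa$ on torsion $\cO$-modules. We will show that $\tD$ is defined on this category, and we write $\bV(\pi)$ for the Galois representation underlying $\tD(\pi)$. Let $\omega$ be the mod-$p$ cyclotomic character.

\begin{thm}\label{A}
The functor $\bV$ induces a bijection of isomorphism classes
\[
\left\{\begin{array}{c}
\text{absolutely irreducible}\\ \text{admissible supersingular}\\ \text{$k$-representations of $\wt G$ of type $\kappa$}
\end{array}\right\}\cong
\left\{\begin{array}{c}
\text{absolutely irreducible}\\ \text{$k$-representations $\rho$ of $\GQp$ with}\\ \text{$\rho(g)^{p^2-1}=\omega(g)^{-\kappa}$ on inertia}
\end{array}\right\}.
\]
Such a $\rho$ has dimension $2n$, or possibly $n$ if $n$ is odd.
\end{thm}

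For $n=2$ this is Witthaus's theorem, by \cite[Lemma 5.21]{W2}. For $n>2$, dimension and invariance under twists no longer characterize the image, since they do not distinguish $\kappa$ from $-\kappa$. Letting $\kappa$ vary and adding the known case $\kappa=0$, we see that the supersingular representations of $\wt G$ correspond to the irreducible $\rho$ of dimension $>1$ whose projective image of inertia is killed by $p^2-1$.

To describe the whole image of $\tD$, let $\wt T$ be the preimage of the diagonal torus. We call a finite dimensional smooth $E$-representation $\tau$ of $\wt T$ \emph{wild} if it is wildly ramified along the coroot, is bounded on the preimage of the center, and has slopes strictly between $0$ and $1$ (Definition \ref{wild}). In Section \ref{crys} we attach to $\tau$ a potentially crystalline representation $V(\tau)$ of $\GQp$. Its Dieudonn\'e module is $\tau\oplus\tau'$, where $\tau'$ is a twist of the Weyl conjugate of $\tau$. The only non-trivial step of its Hodge filtration is
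\[
\Fil^1=\{(-\fg v,v)\},\qquad \fg=\int_{\bQ_p}\tau\begin{mat}x&0\\0&-1/x\end{mat}\varepsilon(-x)\,dx,
\]
where $\varepsilon$ is an additive character and the matrix is suitably lifted to $\wt T$. The $(\varphi,\Gamma)$-module of $V(\tau)$ has a natural metaplectic structure $\tD(\tau)$. If $\tau$ is absolutely irreducible, then $V(\tau)$ has dimension $2n^2$.

\begin{definition}
Let $\sC_\kappa$ be the full category of torsion metaplectic $(\varphi,\Gamma)$-modules of the form $D_1/D_2$, where $D_2\subset D_1$ are lattices in $\tD(\tau_1)\oplus\dots\oplus\tD(\tau_r)$ for some irreducible wild $\tau_i$ of type $\kappa$. Let $\widehat\sC_\kappa$ consist of the metaplectic $(\varphi,\Gamma)$-modules in characteristic zero having a lattice $D_0$ with $D_0/\varpi^m\in\sC_\kappa$ for all $m$.
\end{definition}

The following is our main result.

\begin{thm}\label{B}
Every object of $\Mod$ has finite length, and $\tD$ is an equivalence of abelian categories
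\[
\tD\colon\Mod\xrightarrow{\ \sim\ }\sC_\kappa .
\]
\end{thm}

There is no genericity hypothesis, no central character is fixed, and $p=3$ is allowed. In contrast to the case of $G$, one does not pass to a quotient category. Now let $\Ban$ be the category of admissible unitary $E$-Banach space representations of type $\kappa$ which are topologically of finite length.

\begin{thm}\label{C}
The objects of $\Ban$ are residually of finite length, and $\tD$ induces an equivalence $\Ban\simeq\widehat\sC_\kappa$. In particular it is a bijection from the topologically irreducible representations to the irreducible metaplectic $(\varphi,\Gamma)$-modules in $\widehat\sC_\kappa$. If $\Pi$ is absolutely irreducible, then $\dim_E\bV(\Pi)\le2n^2$, and this bound is attained for $E$ large enough.
\end{thm}

For $n=2$ the bound is the dimension $8$ suggested in \cite[\S1.4]{W2}.

The proof of Theorem \ref{B} has three parts, each with a model in the theory for $G$. First, every object of $\Mod$ is a subquotient of a wild principal series in characteristic zero (Proposition \ref{density}). Here we use Pa\v{s}k\={u}nas's gluing of injective modules \cite{Pa04,Pa10}, the idea of capture from \cite{CDP}, and the congruences between wild types and the trivial character exploited by Emerton--Pa\v{s}k\={u}nas \cite{EP}. Second, the completion of such a principal series has $(\varphi,\Gamma)$-module $\tD(\tau)$ (Proposition \ref{completion}). This follows the strategy of \cite{BB}, with Kisin's gluing argument \cite{Kis} in place of Wach modules. Third, every subobject of $\tD(\pi)$ comes from a subrepresentation of $\pi$ (Proposition \ref{sub}). The analogue for $G$ is in \cite{CD}, and our direct proof rests on the matrix identity behind Colmez's formula for the Weyl involution. Theorem \ref{C} then follows by the polynomial identity argument of \cite{CDP}. For Theorem \ref{A} we use, as Witthaus does, a computation of Herzig.

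\subsection{Outlook}
We describe $\sC_\kappa$ by generators. For $G$ one also has equations, essentially the Cayley--Hamilton identity of a two-dimensional pseudocharacter \cite{Pa13}. We do not know equations of this kind for $\sC_\kappa$. Nor do we treat $p=2$, where the cover is wildly ramified.

\subsection{Conventions and notations}
We write $B\supset T\supset Z$ for the upper triangular, diagonal and scalar matrices, $P=\begin{mat}\bQ_p^\times&\bQ_p\\0&1\end{mat}$ and $K=\GL_2(\bZ_p)$. The principal congruence subgroups are $K_m$, and $I\supset I_1$ are the Iwahori subgroup and its pro-$p$ radical. A tilde denotes the preimage in $\wt G$. Representations of subgroups containing $\mu$ have type $\kappa$ unless they are duals. We normalize $\val(p)=1$, $|p|=p^{-1}\in\bQ$ and $\int_{\bZ_p}dx=1$, and we write $\|\cdot\|$ for norms on $E$-vector spaces. Finally $(-)^\vee=\Hom^{\mathrm{cts}}_{\cO}(-,E/\cO)$, and $(-)^*$ is the linear dual.

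\section{Genuine representation theory}

In this section we show that wild principal series account for all of $\Mod$.

\subsection{Recollection}
We also write $\omega\colon\bZ_p^\times\to\mu$ for the Teichm\"uller character. The tame symbol is $(a,b)=\omega\big((-1)^{\val(a)\val(b)}b^{\val(a)}a^{-\val(b)}\big)$. The group $\wt G$ is the set $G\times\mu$ with multiplication given by the cocycle \cite[\S0.1]{KP}
\[
\sigma(g_1,g_2)=\left(\frac{\mathfrak c(g_1g_2)}{\mathfrak c(g_1)},\frac{\mathfrak c(g_1g_2)}{\mathfrak c(g_2)\det g_1}\right),
\]
where $\mathfrak c(g)$ is the first non-zero entry of the bottom row of $g$. The section $g\mapsto(g,1)$ is a homomorphism on $P$. Let $u(x)$, $t(a)$, $w$ be the images of $\begin{mat}1&x\\0&1\end{mat}$, $\begin{mat}a&0\\0&1\end{mat}$, $\begin{mat}0&1\\1&0\end{mat}$ under this section. Then $w^2=1$, and we write $g^w=wgw$. Put
\[
\bar u(x)=u(x)^w,\quad t'(a)=t(a)^w,\quad h(x)=t(x)t'(-1/x),\quad F=t(p),\quad\beta=wF.
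\]
Evaluating the cocycle gives
\begin{equation}\label{rel}
t(a)t'(d)=(a,d)\,t'(d)t(a),\qquad u(x)=\bar u(1/x)\,h(x)\,w\,\bar u(1/x).
\end{equation}
For $s\in\wt T$ above $\diag(a,d)$ put $\alpha(s)=a/d$, so that $su(x)s^{-1}=u(\alpha(s)x)$. Conjugating the second relation by $s$ gives
\begin{equation}\label{hom}
h(\alpha(s)x)=s\,h(x)\,(s^w)^{-1}.
\end{equation}
We view $K$ as a subgroup of $\wt G$ by the standard splitting, whose image contains $u(\bZ_p)$, $t(\bZ_p^\times)$ and $w$. The group $T\cap K_1$ is central in $\wt T$. For $z\in\wt Z$ one has $zgz^{-1}=(z,\det g)g$. The element $\beta$ normalizes $I_1$, and $\beta^2\in\wt Z$ lies above $p$. We put $N_m=u(p^m\bZ_p)$, $\bar N_m=\bar u(p^m\bZ_p)$ and
\[
\wt T^0=\alpha^{-1}(\bZ_p^\times),\qquad\wt T^+=\alpha^{-1}(\bZ_p\setminus\{0\}),\qquad\wt B^+=N_0\wt T^+.
\]

\begin{lem}\label{nofinite}
A smooth $\cO[\wt G]$-module of type $\kappa$ which is finite as a set is zero.
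\end{lem}

\begin{proof}
The kernel of the action is open and normal, so it contains all $u(x)$ and $\bar u(x)$. By (\ref{rel}), $w$ acts as $t'(-1)$. Hence $t(a)=t'(a)^w$ acts as $t'(a)$, and all symbols $(a,d)$ act trivially. But $\zeta^\kappa-1$ is a unit for a generator $\zeta$ of $\mu$.
\end{proof}

\subsection{Principal series}
Let $\tau$ be a smooth representation of $\wt T$ on a finite dimensional vector space over $E$ or $k$. Let $\pi(\tau)$ be its unnormalized smooth induction from the \emph{lower} triangular subgroup. By (\ref{rel}), the map $f\mapsto[x\mapsto f(u(x))]$ identifies $\pi(\tau)$ with the locally constant functions $\phi\colon\bQ_p\to\tau$ which have the form $\tau(h(x))v$ for large $|x|$. The group $\wt B$ acts by
\begin{equation}\label{act}
(u(b)\phi)(x)=\phi(x+b),\qquad(s\phi)(x)=\tau(s)\phi(x/\alpha(s)).
\end{equation}
The functions $1_{\bZ_p}v$ generate $\pi(\tau)$. The operator $U=\sum_{i=0}^{p-1}u(i)F$ sends $1_{\bZ_p}v$ to $1_{\bZ_p}\tau(F)v$. We need the following form of a well-known adjunction.

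\begin{lem}\label{adj}
Let $\pi$ be a smooth representation of $\wt G$ over $E$ or $k$. Let $\tau\subset\pi^{N_0}$ be a finite dimensional $\wt T^0$-stable subspace with $U\tau=\tau$, and make $\tau$ a representation of $\wt T$ by letting $F$ act as $U$. Then there is a $\wt G$-map $\pi(\tau)\to\pi$ sending $1_{\bZ_p}v$ to $v$.
\end{lem}

\begin{proof}
Put $\hat\tau=\{(1_{\bZ_p}v,v):v\in\tau\}\subset\pi(\tau)\oplus\pi$. We must show that the span of $\wt G\hat\tau$ injects into $\pi(\tau)$. The space $\hat\tau$ is $\wt T^0$-stable and is fixed by $N_0$ and by some $\bar N_c$. Moreover $\hat\tau\subset\sum_iu(i)F\hat\tau$. Since $\wt I\wt ZF^c\subset N_0F^c\wt T^0\bar N_c$, the span $Y$ of $\wt I\wt Z\hat\tau$ lies in $\sum_{a=0}^{p^c-1}u(a)F^c\hat\tau$. The summands have disjoint supports in $\pi(\tau)$, so $Y$ injects into $\pi(\tau)$.

The cosets $g\wt I\wt Z$ correspond bijectively to the balls of $\mathbf P^1(\bQ_p)$, by taking the support of $g(1_{\bZ_p}v)$. The inclusion $g\hat\tau\subset\sum_igu(i)F\hat\tau$ subdivides a ball into $p$ smaller ones. By repeated subdivision, any element of the span of $\wt G\hat\tau$ lies in a sum $\sum_\nu g_\nu Y$ for which the balls are pairwise disjoint. Such a sum injects into $\pi(\tau)$.
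\end{proof}

\begin{definition}\label{wild}
A smooth representation $\tau$ of $\wt T$ on a finite dimensional $E$-vector space is \emph{wild} if
\begin{enumerate}
\item[(a)] the group $\{\diag(x,x^{-1}):x\in1+p\bZ_p\}$ fixes no non-zero vector;
\item[(b)] $\wt Z$ preserves a lattice;
\item[(c)] every eigenvalue $\lambda$ of $\tau(F)$ satisfies $0<\val(\lambda)<1$.
\end{enumerate}
A \emph{standard submodule} of $\pi(\tau)$ is one of the form $\Lambda=\cO[\wt G]M=\cO[P]M$, where $M$ is a finitely generated $\wt K\wt Z$-stable $\cO$-module generating $\pi(\tau)$ over $E[\wt G]$. Such an $M$ exists by (b).
\end{definition}

\subsection{A density result}

\begin{prop}\label{density}
Every $\pi\in\Mod$ is a subquotient of some $\Lambda/\varpi^a$, where $\Lambda\subset\pi(\tau)$ is standard, $\tau$ is wild, and $\wt T^0$ acts on $\tau$ through a finite quotient.
\end{prop}

\begin{proof}
\emph{Step 1: an embedding.} As $\pi$ is generated by a finite $\wt Z$-stable set, some positive power $z$ of $\beta^2$ is central and acts trivially. Let $\mathcal K,\mathcal N,\mathcal I$ be the quotients of $\wt K\wt Z$, $\langle\wt I,\beta\rangle$, $\wt I\wt Z$ by $z^{\bZ}$. These groups are compact, and $\mathcal I$ has index $p+1$ in $\mathcal K$ and index $2$ in $\mathcal N$. The action on the tree gives $\wt G/z^{\bZ}=\mathcal K*_{\mathcal I}\mathcal N$.

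By admissibility, for large $b$ we can embed $\pi|_{\mathcal K}$ in $C^\infty(\mathcal K,E/\cO)^{2b}$ and $\pi|_{\mathcal N}$ in $C^\infty(\mathcal N,E/\cO)^{(p+1)b}$. As $\mathcal I$-modules, the two targets are isomorphic injective objects with finite socle. Each is the direct sum of an injective hull of $\pi$ and an injective complement. The complements have isomorphic socles, so they are isomorphic. Hence there is an $\mathcal I$-isomorphism between the targets which is the identity on $\pi$. It glues them to a representation of $\wt G$ containing $\pi$. Let $\Omega$ be its summand of type $\kappa$.

Since $K_1$ is pro-$p$, the injective module $\Omega|_{K_1}$ is a finite sum of copies of $C^\infty(K_1,E/\cO)$. Put $\Theta^0=\Hom_\cO(E/\cO,\Omega)$ and $\Theta=\Theta^0[1/p]$. Then $\Theta/\Theta^0\cong\Omega$, and $\Theta^0|_{K_1}$ is a finite sum of copies of the space $C^0(K_1,\cO)$ of continuous functions.

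\emph{Step 2: wild subspaces of $\Theta$.} For $m\ge2$ let
\[
C=\begin{pmatrix}1+p^{2m-1}\bZ_p&p^m\bZ_p\\p^m\bZ_p&1+p^{2m-1}\bZ_p\end{pmatrix},
\]
and let $C'$ be the kernel of the homomorphism $g\mapsto g_{11}/g_{22}\bmod p^{2m}$. The group $C/C'$ has order $p$ and is generated by $\delta=\diag(x,x^{-1})$ with $x=1+p^{2m-1}$. The space $Y=(\delta-1)\Theta^{C'}$ is finite dimensional and $\wt T^0$-stable, and $\delta$ fixes no non-zero vector in it. Put
\[
U_m=\sum_{i=0}^{p-1}u(ip^m)F=F\sum_{i=0}^{p-1}u(ip^{m-1}),\qquad\bar U_m=F^{-1}\sum_{j=0}^{p-1}\bar u(jp^{m-1}).
\]
For $v\in Y$, the vector $Fv$ is fixed by $N_{m+1}$ and $\bar N_{m-1}$. The identity $\bar u(c)u(b)=u(b/e)\diag(e^{-1},e)\bar u(c/e)$, where $e=1+bc$, therefore gives
\[
\bar u(jp^{m-1})\,u(ip^m)Fv=u(ip^m)F\delta^{-ij}v\qquad(i,j\in\bZ_p).
\]
Taking $p\mid j$ shows that $U_mv$ is fixed by $\bar N_m$. It is also fixed by $N_m$, and $U_m$ commutes with $T\cap K_1$ on $Y$. So $U_mY\subset Y$. Summing over $0\le i,j<p$ kills the terms with $i\ne0$ and gives $\bar U_mU_m=p$ on $Y$.

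Both $U_m$ and $\bar U_m=pU_m^{-1}$ preserve the lattice $Y\cap\Theta^0$. Hence the slopes of $U_m$ lie in $[0,1]$, and $e_0=\lim_lU_m^{l!}$ and $e_1=\lim_l\bar U_m^{l!}$ are the projectors onto the parts of slope $0$ and $1$. Put $Y_m=(1-e_0-e_1)Y$. This space is stable under $\wt T^0$, whose elements commute with $U_m$ up to roots of unity. Lemma \ref{adj} applies to $\tau_m=F^{-m}Y_m$, which is a wild representation with finite image of $\wt T^0$. We get a map $\pi(\tau_m)\to\Theta$ whose image contains $Y_m$.

\emph{Step 3: density.} Let $\bar v\in\Theta^0/\varpi$, and choose $m$ such that $K_{m-1}$ fixes $\bar v$. By Step 1, $(\Theta^0)^{C'}$ is free over $\cO[C/C']$ and surjects onto $(\Theta^0/\varpi)^{C'}$. As $\bar v$ is $C$-invariant, it is in the image of $\sum_{i=0}^{p-1}\delta^i\equiv(\delta-1)^{p-1}$. So it lifts to some $v\in Y\cap\Theta^0$. We have $U_m\bar v=pF\bar v=0$, and likewise $\bar U_m\bar v=0$. Hence $(1-e_0-e_1)v\in Y_m\cap\Theta^0$ also lifts $\bar v$.

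It follows that the $E$-vector space $\sum_mY_m$ surjects onto $\Omega$. As $\pi$ is finitely generated, it lies in the image of $\pi(\tau)\to\Omega$ for a finite direct sum $\tau$ of the $\tau_m$. If $\Lambda\subset\pi(\tau)$ is standard and $l$ is large, then this map kills $\varpi^l\Lambda$, and the image of $\varpi^{-l}\Lambda$ contains $\pi$.
\end{proof}

\section{Colmez's functor on small representations}

We now define $\tD$ on a class of representations and prove that it is fully faithful there. In this section, representations are smooth and $\cO$-torsion, and $\wt Z$ acts on them through a finite quotient.

\subsection{Metaplectic $(\varphi,\Gamma)$-modules}
Let $\cO_\sE$ be the $p$-adic completion of $\OX[1/X]$ and $\sE=\cO_\sE[1/p]$. An element $s\in\wt T^+$ acts on these rings by $X\mapsto(1+X)^{\alpha(s)}-1$. The next definition restates \cite[Definition 5.5]{W2} in our generality.

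\begin{definition}
A \emph{metaplectic $(\varphi,\Gamma)$-module over $\cO_\sE$} is a finitely generated $\cO_\sE$-module $D$ with a semilinear action of $\wt T^+$, such that $\varphi=F$ and $\Gamma=t(\bZ_p^\times)$ make $D$ an \'etale $(\varphi,\Gamma)$-module and $\wt Z$ acts smoothly on each $D/\varpi^m$. A metaplectic $(\varphi,\Gamma)$-module \emph{over $\sE$} is one of the form $D_0[1/p]$ with $D_0$ as above and free over $\cO_\sE$. We then call $D_0$ a \emph{lattice}.
\end{definition}

A subgroup of finite index in $\wt Z$ commutes with $\varphi$ and $\Gamma$, so $\wt Z$ acts on a torsion object through a finite quotient. The left inverse $\psi$ of $\varphi$ satisfies
\begin{equation}\label{psi}
x=\sum_{i=0}^{p-1}(1+X)^{-i}\varphi\psi\big((1+X)^ix\big).
\end{equation}

\begin{lem}\label{nr}
If $D$ is torsion, then $\bigcap_j\varphi^j(D)$ is finite.
\end{lem}

\begin{proof}
For a subobject $D'$, applying $\psi^j$ shows that $D'\cap\varphi^j(D)=\varphi^j(D')$. So we may assume $\varpi D=0$. Suppose that $x_0=\sum_{i\ge1}a_ix_i$, where all $x_i$ lie in the intersection and $x_1,x_2,\dots$ are independent over $k((X))$. Applying $\varphi^j\psi^j$ gives $a_i\in k((X^{p^j}))$ for all $j$, so $a_i\in k$.
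\end{proof}

\subsection{Small representations}
A representation $S$ of the monoid $\wt B^+$ is a module over $\OX$, with $X=u(1)-1$. It is finitely generated if and only if it is so over $\OX[F]$.

\begin{definition}
We call $S$ \emph{small} if it is finitely generated and $S^{N_0}$ is finite. A representation $\pi$ of $\wt B$ or $\wt G$ is \emph{small} if $\pi=\bigcup_jF^{-j}S$ for a small $\wt B^+$-subrepresentation $S$.
\end{definition}

We recall Colmez's construction, in the form given by Emerton \cite{Em} and Breuil \cite[\S2]{Br15}; see also \cite[\S4.1]{W2}. Let $S$ be small. Then $S^\vee$ is finitely generated over $\OX$, where $X$ acts by transposition, and $\wt T^0$ acts on it contragrediently. Put $D(S)=S^\vee[1/X]$. The linearization of $F$,
\[
\Phi\colon\varphi^*S=S^{\oplus p}\to S,\qquad(v_i)\mapsto\sum_iu(i)Fv_i,
\]
has finite cokernel. Its dual therefore gives an injection $D(S)\to\varphi^*D(S)$ between modules of equal length, which is a bijection. It follows that \emph{$\Phi$ has finite kernel}, and that $D(S)$ is a metaplectic $(\varphi,\Gamma)$-module of type $-\kappa$ whose operator $\psi$ extends the transpose of $F$.

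\begin{lem}\label{fg}
\begin{enumerate}
\item[{\rm(i)}] If $S$ is finitely generated and $S/S'$ is small, then $S'$ is finitely generated. Subquotients of small representations of $\wt B^+$ are small.
\item[{\rm(ii)}] Let $D$ be a torsion metaplectic $(\varphi,\Gamma)$-module of type $-\kappa$. Let $\fN\subset D$ be a finitely generated $\OX$-submodule, stable under $\psi$ and $\wt T^0$, with $\fN[1/X]=D$. Then $S=\fN^\vee$ is small, $D(S)=D$, and $S=\sum_iu(i)FS$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $S_0$ be a finite $N_0\wt T^0$-stable submodule generating $S$, and put $S_j=S_0+\sum_iu(i)FS_{j-1}$. These finite modules increase and exhaust $S$. Denote images in $S/S'$ by a bar. The set $\Phi^{-1}(\bar S_0)$ is finite, so it lies in $\bar S_a^{\oplus p}$ for some $a$.

Let $x\in S'\cap S_j$ with $j>a+1$. Write $x\in S_0+\sum_iu(i)Fx_i$ with $x_i\in S_{j-1}$. Then $(\bar x_i)\in\Phi^{-1}(\bar S_0)$, so $\bar x_i=\bar y_i$ for some $y_i\in S_a$. Now $x_i-y_i\in S'\cap S_{j-1}$ and $x-\sum_iu(i)F(x_i-y_i)\in S'\cap S_{a+1}$. By induction, $S'\cap S_{a+1}$ generates $S'$. Quotients of small representations are small because $\OX$ is noetherian, and the last assertion follows.

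(ii) The module $S^{N_0}=(\fN/X)^\vee$ is finite, and $S=\sum_iu(i)FS$ by (\ref{psi}). If $a$ is a large power of $p$, then $\fN_1=X^a\fN$ satisfies $\varphi(\fN_1)\subset X\fN_1$. Let $A\subset\fN_1$ be the annihilator of the subrepresentation generated by the finite module $(\fN/\fN_1)^\vee$. It is stable under $X$ and $\psi$. By (\ref{psi}), $A\subset X^j\fN_1$ implies $A\subset X^{j+1}\fN_1$. So $A=0$, and $S$ is finitely generated. Finally $D(S)=D$, since $\psi$ determines $\varphi$.
\end{proof}

Let $\pi=\bigcup_jF^{-j}S$ be small, and let $S'\subset\pi$ be a finitely generated $\wt B^+$-subrepresentation. Then $F^jS'\subset S$ for some $j$, so $(S+S')/S$ is finite and $S'$ is small. Hence $D(\pi):=D(S)$ does not depend on $S$ and is functorial. We put
\[
\tD(\pi)=\Hom_{\cO_\sE}(D(\pi),\sE/\cO_\sE),
\]
and we let $\bV(\pi)$ be the Galois representation attached to it by Fontaine's equivalence. In the setting of \cite{W2} these are the functors defined there.

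\begin{prop}\label{exact}
Subquotients of small representations of $\wt B$ are small. The functor $\tD$ is exact, and $\tD(\pi)=0$ if and only if $\pi$ is finite. A small representation of $\wt G$ is admissible of finite length.
\end{prop}

\begin{proof}
Given $\pi'\subset\pi$, apply Lemma \ref{fg}(i) to $S\cap\pi'\subset S$. This gives the first assertion and exactness. We have $D(S)=0$ if and only if $S$ is finite. In that case $F$ is bijective on $S$, so $\pi=S$.

Let $\pi$ be a small representation of $\wt G$. By Lemma \ref{nofinite}, its length is at most that of $\tD(\pi)$. We may take $S$ to be generated by a finite $\wt K\wt Z$-stable module. Then $S$ is $I_1$-stable, because $I_1F^j\subset N_0F^jK$, and $\pi=S+\beta S$ by the Cartan decomposition. Thus $\pi$ is a quotient of an admissible representation of $I_1$, so it is admissible.
\end{proof}

\subsection{Subobjects}

\begin{prop}\label{sub}
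Let $\pi$ be a small representation of $\wt G$. Every subobject of $\tD(\pi)$ is of the form $\tD(\pi')$ for a $\wt G$-subrepresentation $\pi'\subset\pi$.
\end{prop}

\begin{proof}
The subobject is dual to a quotient $D$ of $D(\pi)=S_\pi^\vee[1/X]$, where $S_\pi$ is a small generating $\wt B^+$-subrepresentation. Let $\fN$ be the image of $S_\pi^\vee$ in $D$, and put $S=\fN^\vee\subset S_\pi$. For a ball $\mathsf b=a+p^i\bZ_p\subset\bQ_p$ put $S(\mathsf b)=u(a)F^iS$. By Lemma \ref{fg}(ii), $S(\mathsf b)=\sum S(\mathsf b')$ for every partition of $\mathsf b$ into balls $\mathsf b'$. The $\wt B$-representation $\pi_1=\sum_{\mathsf b}S(\mathsf b)$ satisfies $D(\pi_1)=D$. It suffices to show that $\pi'=\pi_1+w\pi_1$ is $\wt G$-stable and that $\pi'/\pi_1$ is finite.

We first claim that
\begin{equation}\label{ball}
wS(\mathsf b)\subset\pi_1\qquad\text{if }0\notin\mathsf b.
\end{equation}
Let $M$ be a finite set generating $S$ over $\OX[F]$. For any $j_0$, partitioning $\mathsf b$ finely shows that $S(\mathsf b)$ is spanned by vectors $u(b)F^jv$ with $b\in\mathsf b$, $j\ge j_0$ and $v\in M$. By (\ref{rel}),
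\[
wu(b)F^jv=u(1/b)\,h(b)^w\,F^j\,\bar u(p^j/b)v .
\]
For large $j_0$ the element $\bar u(p^j/b)$ fixes $v$, and then the right-hand side lies in $\wt Bv\subset\pi_1$. This proves (\ref{ball}).

It follows that $\pi'=\pi_1+wS(p^i\bZ_p)$ for every $i$. Let $x\ne0$, and take $i$ so large that $0\notin1/x+p^i\bZ_p$. As $u(x)w\in w\wt Bwu(1/x)$ by (\ref{rel}), we get
\[
u(x)wS(p^i\bZ_p)\subset w\wt BwS(1/x+p^i\bZ_p)\subset w\pi_1.
\]
So $\pi'$ is stable under all $u(x)$. It is clearly stable under $w$ and $\wt T$, hence under $\wt G$.

By (\ref{ball}), $\pi'/\pi_1$ is a quotient of $S/\sum S(\mathsf b)$, the sum being over the balls $\mathsf b\subset\bZ_p\setminus\{0\}$. An element of the dual of this module is an $x\in\fN$ with $\psi((1+X)^i\psi^jx)=0$ for all $j\ge0$ and $0<i<p$. By (\ref{psi}), $x=\varphi^j\psi^jx$ for all $j$. Lemma \ref{nr} shows that there are only finitely many such $x$.
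\end{proof}

\begin{cor}\label{ff}
The functor $\tD$ is fully faithful on small representations of $\wt G$.
\end{cor}

\begin{proof}
It is exact and kills no non-zero object, so it is faithful and reflects isomorphisms. The graph of a morphism $\tD(\pi_1)\to\tD(\pi_2)$ is $\tD(\pi')$ for some $\pi'\subset\pi_1\oplus\pi_2$. The projection $\pi'\to\pi_1$ is then an isomorphism, and $\pi'$ is the graph of the required map.
\end{proof}

\section{Wild principal series and Galois representations}

In this section $\tau$ is wild, and $c\ge2$ is such that $T\cap K_c$ acts trivially on it. We define representations of $\wt T$ by
\[
\tau'(s)=|\alpha(s)|^{-1}\tau(s^w),\qquad J=\tau\oplus\tau'.
\]
Since $\tau'(F)=p\,\tau(\beta^2F^{-1})$, the slopes of $\tau'(F)$ are the numbers $1-r$, where $r$ runs through the slopes of $\tau(F)$.

\subsection{Gauss sums}
Integrals involving $h$ are understood as sums over the sets $p^j\bZ_p^\times$, $j\in\bZ$. By Definition \ref{wild}(a), the terms with $j\gg0$ vanish. Let $\Sigma\subset\bar E$ be the set of $p$-power roots of unity of order at least $p^c$. For $\zeta\in\Sigma$ put
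\[
\fg(\zeta)=\int_{\bZ_p}\tau(h(x))\zeta^{-x}dx,\qquad L_\zeta=\{(-\fg(\zeta)v,v)\}\subset J\otimes\bar E .
\]
Let $e_\zeta$ be the function $\zeta^x$ on $\bZ_p$, extended by zero. We let $\wt B$ act on $C_c^\infty(\bQ_p,J)$ as in (\ref{act}).

\begin{lem}\label{gauss}
\begin{enumerate}
\item[{\rm(i)}] The operator $\fg(\zeta)$ is invertible. If $s\in\wt T^+$ and $\zeta^{\alpha(s)}\in\Sigma$, then $L_\zeta=J(s)L_{\zeta^{\alpha(s)}}$.
\item[{\rm(ii)}] There is a $\wt B$-equivariant surjection $C_c^\infty(\bQ_p,J)\to\pi(\tau)$ whose kernel is spanned over $\bar E$ by the spaces $F^j(e_\zeta L_\zeta)$, for $j\in\bZ$ and $\zeta\in\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We decompose $\tau\otimes\bar E$ under the central subgroup $T\cap K_1$. We may then assume that all characters occurring in $x\mapsto\tau(\diag(x,x^{-1}))$, $x\in\bZ_p^\times$, have the same conductor $p^f$, where $2\le f\le c$. By (\ref{hom}), the contribution of $p^j\bZ_p^\times$ to $\fg(\zeta)$ is
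\[
p^{-j}\tau(F)^j\Big(\int_{\bZ_p^\times}\tau(\diag(x,-x^{-1}))\zeta^{-p^jx}dx\Big)\tau(F^w)^{-j}.
\]
The middle factor is diagonalizable, with Gauss sums as eigenvalues. It is invertible if $\zeta^{p^j}$ has order $p^f$, and zero otherwise. So $\fg(\zeta)$ is invertible. Write $\alpha=\alpha(s)$. By (\ref{hom}),
\[
\tau(s)\fg(\zeta^\alpha)=\Big(\int_{\alpha\bZ_p}\tau(h(x))\zeta^{-x}dx\Big)\tau'(s)=\fg(\zeta)\tau'(s),
\]
because $\zeta^{p^j}$ has order $>p^c$ for $j<\val(\alpha)$.

(ii) For $\phi\in C_c^\infty(\bQ_p,\tau')$ put $(h*\phi)(x)=\int\tau(h(y))\phi(x-y)dy$. This function is locally constant and equals $\tau(h(x))\int\phi$ for large $|x|$. So $(\phi_1,\phi_2)\mapsto\phi_1+h*\phi_2$ is a surjection onto $\pi(\tau)$, and it is equivariant by (\ref{hom}). Its kernel projects isomorphically onto the space of those $\phi_2$ with $\int\phi_2=0$.

The scalar functions of integral zero are spanned by the $e_\zeta(p^{-j}x)$. Indeed, up to constants, the Fourier transforms of the latter are the characteristic functions of the balls $y(1+p^i\bZ_p)$ with $y\ne0$ and $i\ge c$. It remains to check that $h*(e_\zeta v)=e_\zeta\fg(\zeta)v$. On $\bZ_p$ this is the definition of $\fg(\zeta)$. For $x\notin\bZ_p$ the integral $\int_{\bZ_p}\tau(h(x-y))\zeta^ydy$ vanishes, as $\tau(h(x-y))$ depends only on $y$ modulo $p^{c-1}$.
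\end{proof}

\subsection{The Galois representation $V(\tau)$}\label{crys}
Let $\varepsilon\colon\bQ_p/\bZ_p\cong\mu_{p^\infty}$ be the choice of roots of unity used in Fontaine's equivalence, and let $L=\bQ_p(\mu_{p^c})$. We make $J$ a filtered $(\varphi,\operatorname{Gal}(L/\bQ_p))$-module with coefficients in $E$. The Frobenius is $J(F)$, and the automorphism $\zeta\mapsto\zeta^a$ acts by $J(t(a))$. On $L\otimes_{\bQ_p}J$ we let $\Fil^0$ be everything, $\Fil^2=0$ and
\[
\Fil^1=\{(-\fg v,v):v\in L\otimes_{\bQ_p}\tau\},\qquad\fg=\int_{\bQ_p}\varepsilon(-x)\otimes\tau(h(x))\,dx .
\]
By the proof of Lemma \ref{gauss}(i), only $p^{-c}\bZ_p$ contributes to the integral. For $m\ge c$, and under any embedding of $\bQ_p(\mu_{p^m})$ in $\bar E$, we have
\begin{equation}\label{fil}
\Fil^1=J(F)^{-m}L_{\varepsilon(p^{-m})}.
\end{equation}
The same lemma shows that $\Fil^1$ is stable under $\operatorname{Gal}(L/\bQ_p)$ and under $\wt Z$.

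\begin{lem}\label{wa}
The filtered module $J$ is weakly admissible. If $\tau$ is absolutely irreducible, then $J$ has no proper non-zero weakly admissible $\wt T$-stable subspace.
\end{lem}

\begin{proof}
We have $t_N(J)=t_H(J)$. We may enlarge $E$. The construction is exact in $\tau$, and weak admissibility is stable under extensions, so we may assume that $\tau$ is absolutely irreducible. The elements of $\wt Z$ preserve the filtration and commute with $\varphi$ and the Galois action up to roots of unity. Hence the Harder--Narasimhan filtration of $J$ is $\wt T$-stable.

The group in Definition \ref{wild}(a) acts on $\tau$ and $\tau'$ by mutually inverse non-trivial characters of odd order. So $\tau\not\cong\tau'$, and these are the only proper non-zero $\wt T$-stable subspaces. Since $\fg$ is invertible, both satisfy $t_H=0<t_N$.
\end{proof}

Let $V(\tau)$ be the representation of $\GQp$, crystalline over $L$, with filtered module $J$. Let $\sR^+\subset\sR$ be the ring of analytic functions on the open unit disc and the Robba ring, both over $E$. Let $\cO_\sE^\dagger\subset\sE^\dagger\subset\sR$ be the rings of integral and of bounded elements. We let $\wt T^+$ act diagonally on $\sR\otimes J^*$, and we put
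\[
\cM=\{x\in\sR^+\otimes J^*:\ x(\zeta-1)\text{ vanishes on }L_\zeta\text{ for all }\zeta\in\Sigma\}.
\]
This is a closed submodule containing $\log(1+X)\,\sR^+\otimes J^*$, so it is free of rank $\dim J$ over $\sR^+$. We have $\psi(x)(\zeta-1)=\frac1p\sum_{\eta^p=\zeta}x(\eta-1)\circ J(F)$. Thus Lemma \ref{gauss}(i) shows that $\cM$ is stable under $\psi$ and $\wt T^0$.

Berger \cite[\S II.2]{Be08} attaches to the filtered module $J^*$ the submodule of $\sR[1/\log(1+X)]\otimes J^*$ of elements whose expansion at $\varepsilon(p^{-m})-1$ lies in $\varphi^m\Fil^0$ for all large $m$. By (\ref{fil}) this is $\sR\otimes_{\sR^+}\cM$. By \cite[Th\'eor\`emes B, C]{Be08}, it is \'etale and is the $(\varphi,\Gamma)$-module of $V(\tau)^*$ over $\sR$. An \'etale $\varphi$-module over $\sR$ has a unique \'etale model $D^\dagger$ over $\sE^\dagger$ \cite[Theorem 6.3.3]{Ke05}. By uniqueness, $D^\dagger$ is stable under $\wt Z$.

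Take an \'etale $(\varphi,\Gamma)$-stable $\cO_\sE^\dagger$-lattice in $D^\dagger$, and let $D_0^\dagger$ be the sum of its $\wt Z$-translates. By Definition \ref{wild}(b), finitely many translates suffice. Then $D_0=\cO_\sE\otimes D_0^\dagger$ is a metaplectic $(\varphi,\Gamma)$-module of type $-\kappa$.

\begin{definition}
We let $\tD(\tau)$ be the dual of $D_0[1/p]$. Its underlying Galois representation is $V(\tau)$.
\end{definition}

\begin{lem}\label{kisin}
The $\OX$-module $\fM=\cM\cap D_0^\dagger$ is free, and a basis of it is also a basis of $\cM$ and of $D_0$. It is stable under $\psi$ and $\wt T^0$. Every bounded subset $A\subset\cM$ which is stable under $\psi$ and $1+X$ lies in some $p^{-a}\fM$.
\end{lem}

\begin{proof}
We argue as in \cite[Lemma 1.3.13]{Kis}. Let $d=\dim J$. One has $\GL_d(\sR)=\GL_d(\sR^+)\GL_d(\sE^\dagger)$ by \cite[Proposition 6.5]{Ke04}, so $\cM$ and $D^\dagger$ have a common basis. Since $\sR^+\cap\cO_\sE^\dagger=\OX$, the module $\fM$ is finitely generated of rank $d$, and this basis is a basis of $\fM[1/p]$. As $\fM/\varpi$ embeds in $D_0/\varpi$, it is free over $k\llbracket X\rrbracket$. So $\fM$ is free, and it spans $D_0$ by a rank count. Stability is clear.

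For the last assertion, use coordinates in a basis of $\fM$. Let $\|\cdot\|_\rho$ be the Gauss norm of radius $\rho$, and put $b(\rho)=\sup_{x\in A}\|x\|_\rho<\infty$. The entries of the matrix of $\varphi$ lie in $\cO_\sE^\dagger$. So there are $l$ and $\rho_0<1$ such that their norms are at most $\rho^{-l}$ for $\rho_0\le\rho<1$. We may also assume that $\|\varphi(f)\|_\rho=\|f\|_{\rho^p}$ in this range. Then (\ref{psi}) gives $b(\rho)\le\rho^{-l}b(\rho^p)$. Iterating, we get $b(\rho_0^{1/p^j})\le\rho_0^{-l/(p-1)}b(\rho_0)$ for all $j$. Hence the coefficients of the elements of $A$ are uniformly bounded.
\end{proof}

\subsection{Unitary completions}

\begin{prop}\label{completion}
Let $\Lambda\subset\pi(\tau)$ be standard. Then every $\Lambda/\varpi^m$ is small, and there is a lattice $D_\Lambda\subset\tD(\tau)$ with $\tD(\Lambda/\varpi^m)\cong D_\Lambda/\varpi^m$, compatibly in $m$.
\end{prop}

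\begin{proof}
The Amice transform identifies $\sR^+\otimes J^*$ with the dual of the locally analytic functions $\bZ_p\to J$. The transposes of $u(1)$, of $F$ and of $s\in\wt T^0$ are $1+X$, $\psi$ and $s^{-1}$. Moreover $x(\zeta-1)(v)=x(e_\zeta v)$.

Choose $r<1$ larger than all slopes of $J(F)$, so that $\|J(F)^{-j}\|=O(p^{jr})$. Recall that $x$ has \emph{order $r$} if
\[
\Big\|x\Big(1_{a+p^j\bZ_p}(z)\Big(\frac{z-a}{p^j}\Big)^iv\Big)\Big\|\le Cp^{jr}\|v\|\qquad(a\in\bZ_p,\ i,j\ge0,\ v\in J).
\]
We use the theorem of Amice--V\'elu and Vishik \cite[\S II.3]{Col0}: a linear form on locally constant functions satisfying this bound for $i=0$ extends uniquely to a distribution of order $r$, and the extensions obtained for a fixed $C$ form a bounded set. Every element of $\fM$ has order $r$, because $\fM$ is bounded in $\sR^+\otimes J^*$ and stable under the transposes of all $u(a)F^j$.

Let $Q=\varprojlim_\psi\fM$, a compact $\cO$-module. Let $\Lambda^d=\Hom_\cO(\Lambda,\cO)$, with the topology of pointwise convergence. To $(x_j)\in Q$ we attach the linear form
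\[
\ell(\phi)=x_j(F^j\phi)\qquad(j\gg0)
\]
on $C_c^\infty(\bQ_p,J)$. It factors through $\pi(\tau)$ by Lemma \ref{gauss}(ii), and it determines $(x_j)$ by the uniqueness just recalled. The set of forms so obtained is $\wt B$-stable, and each $\ell(\phi)$ is a continuous function on $Q$. As $\Lambda$ is finitely generated over $\cO[P]$, we get a continuous injection $Q\to p^{-a}\Lambda^d$ for some $a$.

Conversely, let $\ell\in\Lambda^d$. Its values on the functions $u(b)F^j(1_{\bZ_p}v)$ with $\|v\|\le1$ are bounded independently of $\ell$, $b$ and $j$. So its restriction to $C^\infty(\bZ_p,J)$ extends to a distribution $x_\ell$ of order $r$, and the set $A=\{x_\ell:\ell\in\Lambda^d\}$ is bounded. It lies in $\cM$ by Lemma \ref{gauss}(ii). By uniqueness, $x_{\ell\circ F}=\psi(x_\ell)$ and $x_{\ell\circ u(1)}=(1+X)x_\ell$. Lemma \ref{kisin} now gives $A\subset p^{-a}\fM$, after increasing $a$. Hence $(p^ax_{\ell\circ F^{-j}})_j$ is an element of $Q$ mapping to $p^a\ell$. We have shown that
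\[
p^a\Lambda^d\subset Q\subset p^{-a}\Lambda^d .
\]

By Schikhof duality \cite[Theorem 1.2]{ST}, the $\varpi$-adic completion $\hat\Lambda$ is commensurable with the $\wt B$-stable lattice $\Lambda'=\Hom^{\mathrm{cts}}_\cO(Q,\cO)$. We have $\Lambda'/\varpi^m=\varinjlim_FS$, where $S=(\fM/\varpi^m)^\vee$. By Lemma \ref{fg}(ii), $S$ is small with $D(S)=D_0/\varpi^m$. The kernel of $S\to\varinjlim_FS$ is finitely generated by Lemma \ref{fg}(i). Its generators are killed by a power of $F$, so it is finite. Thus $\Lambda'/\varpi^m$ is small and $\tD(\Lambda'/\varpi^m)=D_0^*/\varpi^m$.

After scaling, $\varpi^b\Lambda'\subset\hat\Lambda\subset\Lambda'$ for some $b$. Then $\Lambda/\varpi^m$ is a subquotient of $\Lambda'/\varpi^{b+m}$, so it is small. By exactness of $\tD$, we can take for $D_\Lambda$ the preimage of $\tD(\hat\Lambda/\varpi^b\Lambda')$ in $D_0^*$.
\end{proof}

The representation $\tau$ of Proposition \ref{density} need not be semisimple. We remedy this by a perturbation.

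\begin{lem}\label{perturb}
Suppose that $\wt T^0$ acts on $\tau$ through a finite quotient. Given a standard $\Lambda\subset\pi(\tau)$ and $m\ge1$, there are a semisimple wild $\tau_1$ and a standard $\Lambda_1\subset\pi(\tau_1)$ with $\Lambda_1/\varpi^m\cong\Lambda/\varpi^m$.
\end{lem}

\begin{proof}
The eigenspaces in $\tau$ of the group $\{\diag(x,x^{-1}):x^{p-1}=1\}$ are $\wt T^0$-stable, and $F$ permutes them in cycles of length $n$. So $\tau$ is induced from a representation $\tau_0$ of $\langle\wt T^0,F^n\rangle$. The operator $\tau_0(F^n)$ lies in the semisimple algebra $\End_{\wt T^0}(\tau_0)$, where semisimple elements are dense. Hence there are semisimple representations $\tau_1$ on the space of $\tau$, with the same action of $\wt T^0$, such that $\tau_1(F)$ is arbitrarily close to $\tau(F)$. They are wild once they are close enough.

Restricting functions to $\wt K\wt Z$ identifies $\pi(\tau_1)$ with $\pi(\tau)$ as a representation of $\wt K\wt Z$. For fixed $g$ and $v$, the vector $gv$ computed in $\pi(\tau_1)$ varies continuously with $\tau_1$ inside a fixed finite dimensional space. Write $\Lambda=\cO[\wt G]M$, and let $\Lambda_1$ be generated by $M$ in $\pi(\tau_1)$. Given $l$, express a basis of $\pi(\tau)^{K_l}$ through vectors $gv$ with $v\in M$. Evaluate these expressions in $\pi(\tau_1)$ and average over $K_l$. This shows that, for all $\tau_1$ close to $\tau$, the module $\Lambda_1$ contains a fixed lattice of $\pi(\tau)^{K_l}$. In particular $\Lambda_1$ is standard.

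The kernel of $\cInd_{\wt K\wt Z}^{\wt G}(M/\varpi^m)\to\Lambda/\varpi^m$ is finitely generated, by Lemma \ref{fg}(i) applied to the $\wt B^+$-span of $M/\varpi^m$. Lift its generators to the kernel of $\cInd M\to\Lambda$. Their images in $\pi(\tau_1)$ lie in a fixed $\pi(\tau)^{K_l}$ and tend to $0$ as $\tau_1\to\tau$. So they lie in $\varpi^m\Lambda_1$ for $\tau_1$ close to $\tau$, and we obtain a surjection $\Lambda/\varpi^m\to\Lambda_1/\varpi^m$. By Proposition \ref{completion}, the images of both sides under $\tD$ have the same length. The kernel therefore vanishes, by Proposition \ref{exact} and Lemma \ref{nofinite}.
\end{proof}

\section{The metaplectic Montr\'eal functor}

\subsection{Torsion representations}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\pi\in\Mod$. By Proposition \ref{density} and Lemma \ref{perturb}, $\pi$ is a subquotient of some $\Lambda/\varpi^m$, with $\Lambda\subset\pi(\tau)$ standard and $\tau$ a direct sum of irreducible wild representations. By Propositions \ref{completion} and \ref{exact}, $\pi$ is small and of finite length, and $\tD(\pi)$ is a subquotient of $D_\Lambda/\varpi^m$. So $\tD(\pi)\in\sC_\kappa$. The functor is fully faithful by Corollary \ref{ff}.

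Conversely, any two lattices in $\tD(\tau)$ are commensurable. So each object of $\sC_\kappa$ is a subquotient of some $D_\Lambda/\varpi^m=\tD(\Lambda/\varpi^m)$. By Proposition \ref{sub} it is the image of a subquotient of $\Lambda/\varpi^m$, and this subquotient lies in $\Mod$ by Proposition \ref{exact}.
\end{proof}

\subsection{Banach space representations}
Let $\Pi$ be a unitary Banach space representation with an invariant unit ball $\Pi^0$. If $\Pi^0/\varpi$ lies in $\Mod$, we put $\tD(\Pi)=(\varprojlim_m\tD(\Pi^0/\varpi^m))[1/p]$, and we define $\bV(\Pi)$ in the same way.

\begin{proof}[Proof of Theorem \ref{C}]
Regard $\bV$ as an exact faithful functor from $\Mod$ to finite $\cO$-modules, and let $R$ be its profinite ring of endomorphisms. By \cite[\S IV.4]{Gab}, $\bV$ identifies $\Mod$ with the category of finite discrete $R$-modules. Passing to unions and Pontryagin duals, we get an anti-equivalence from the representations which are unions of objects of $\Mod$ to the profinite right $R$-modules.

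For irreducible wild $\tau$, the ring $R$ acts on $V(\tau)=(\varprojlim_m\bV(\Lambda/\varpi^m))[1/p]$. It commutes with the action of the division algebra $\End_{\wt T}(\tau)$ induced by functoriality. By the proof of Theorem \ref{B}, $R$ acts faithfully on the product of these spaces. Over a maximal subfield $E'$ of $\End_{\wt T}(\tau)$, the representation $\tau$ is absolutely irreducible. It has dimension $n^2$ over $E'$, since the radical of the $\kappa$-th power of the commutator pairing on $T$ has index $n^4$. So $\dim_{E'}V(\tau)=2n^2$. By the Amitsur--Levitzki theorem, $R$ satisfies the standard identity of degree $4n^2$, which fails for matrices of size $2n^2+1$.

Let $\Pi\in\Ban$ be topologically irreducible, and let $\mathsf m$ be the $R$-module corresponding to $\Pi/\Pi^0$. It is $\cO$-torsion free. By \cite[Theorem 3.5]{ST}, every proper subrepresentation of $\Pi/\Pi^0$ is killed by a power of $\varpi$. So for $0\ne x\in\mathsf m$, the closed submodule $xR$ contains some $\varpi^a\mathsf m$. Thus $\mathsf m[1/p]$ is a simple $R[1/p]$-module. Its endomorphisms are continuous on $xR$, so they correspond to the continuous endomorphisms of $\Pi$.

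By \cite[Theorem 1.1]{DS}, the division algebra $\End_{\wt G}(\Pi)$ is finite dimensional over $E$, and equals $E$ if $\Pi$ is absolutely irreducible. The Jacobson density theorem and the identity above show that $\mathsf m[1/p]$ has dimension at most $2n^2$ over this algebra. Hence the compact module $\mathsf m$ is finite free over $\cO$, and $\Pi^0/\varpi$ has finite length. We also get $\dim\bV(\Pi)\le2n^2$ in the absolutely irreducible case. By d\'evissage, all objects of $\Ban$ are residually of finite length.

A unit ball $\Pi^0$ is now the same as a system $(\pi_m)$ in $\Mod$ with $\pi_{m+1}/\varpi^m=\pi_m$ and $\pi_m$ flat over $\cO/\varpi^m$. Flatness means that $\ker\varpi=\operatorname{im}\varpi^{m-1}$, so it is preserved and reflected by $\tD$. Lattices in objects of $\widehat\sC_\kappa$ have the same description in $\sC_\kappa$. Inverting $p$ in Theorem \ref{B} therefore gives $\Ban\simeq\widehat\sC_\kappa$. As $\sC_\kappa$, and hence $\widehat\sC_\kappa$, is closed under subobjects, irreducible objects correspond. Finally, if $\tau$ is wild and absolutely irreducible, then $\tD(\tau)\in\widehat\sC_\kappa$ has dimension $2n^2$ and is absolutely irreducible by Lemma \ref{wa}.
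\end{proof}

\subsection{Images of supersingular representations}
As in \cite{W2}, an irreducible $k$-representation is \emph{supersingular} if it is not a subquotient of a principal series. The objects on both sides of Theorem \ref{A} have only scalar endomorphisms, and finite fields have trivial Brauer group. By Galois descent we may therefore enlarge $k$ by finite extensions whenever we wish.

Let $\omega_d$ be the fundamental character of level $d$. We identify $\bZ_{(p)}/\bZ$ with the group of tame characters of inertia by $e/(p^d-1)\mapsto\omega_d^e$. The absolutely irreducible representations of $\GQp$ are the unramified twists of the $\Ind\omega_d^e$ for which $e/(p^d-1)$ has an orbit of size $d$ under multiplication by $p$ \cite[\S2.1]{Be10}. The condition in Theorem \ref{A} says that this orbit lies in
\[
\Xi=\Big\{\xi\in\bZ_{(p)}/\bZ:\ (p^2-1)\xi=-\frac{\kappa}{p-1}\Big\}.
\]
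For $\xi\in\Xi$ we have $(p^{2j}-1)\xi=-j\kappa/(p-1)$, which vanishes if and only if $n\mid j$. So $d=2n$, or $d=n$ is odd. In particular $d>1$.

We use the following computation of Herzig \cite[Corollary 4.12]{W2}; see also \cite[Proposition 3.2.4.2]{BHHMS}.

\begin{prop}\label{herzig}
In a smooth $k$-representation of $P$, let $(v_i)_{i\in\bZ/d}$ be linearly independent $N_0$-invariant $\Gamma$-eigenvectors, with $\Gamma$ acting on $v_0$ by $\omega^a$. Suppose that $X^{r_i}Fv_{i-1}\in k^\times v_i$ for $1\le i\le d$, where the $r_i\ge0$ are not all zero. Let $S$ be the $k\llbracket X\rrbracket[F]$-module they generate. Then the dual of the Galois representation attached to $S^\vee[1/X]$ is an unramified twist of $\omega^{a-1}\otimes\Ind\omega_d^e$, where $e=(p^{d-1}r_1+\dots+pr_{d-1}+r_d)/(p-1)$.
\end{prop}

By (\ref{rel}), if $T\cap K$ acts on a vector $v$ by $\omega^a\otimes\omega^b$, then it acts on $\beta v$ by $\omega^{b-\kappa}\otimes\omega^a$. This suggests the next definition.

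\begin{definition}
A \emph{weight cycle} is a sequence $(a_i,r_i)_{i\in\bZ}$, with $a_i\in\bZ/(p-1)$ and $0\le r_i\le p-1$, such that $a_i-a_{i-1}\equiv r_i$, $r_{i+2}=r_i$ and $a_{i+2}=a_i-\kappa$. We attach to it the $K$-representations $\sigma_i=\Sym^{r_i}k^2\otimes\det^{a_{i-1}}$ and the element
\[
\xi=\frac{(a_0-1)(p^2-1)+pr_1+r_0}{(p-1)(p^2-1)}\in\bZ_{(p)}/\bZ.
\]
\end{definition}

\begin{lem}\label{cycles}
This is a bijection from the set of weight cycles to $\Xi$. Shifting the index by one corresponds to multiplication by $p$.
\end{lem}

\begin{proof}
A cycle is the same as a triple $(a_0,r_0,r_1)$ with $r_0+r_1\equiv-\kappa\bmod p-1$. As $\kappa\not\equiv0$, the number $pr_1+r_0$ runs once through the integers in $[0,p^2-1)$ congruent to $-\kappa$. So the numerator of $\xi$ runs once through the classes modulo $(p-1)(p^2-1)$ which are congruent to $-\kappa$ modulo $p-1$. The second assertion follows from $p(pr_1+r_0)=r_1(p^2-1)+pr_0+r_1$.
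\end{proof}

Fix $\xi\in\Xi$ and $\lambda\in k^\times$. The corresponding cycle has minimal period $d$, the size of the orbit of $\xi$. Let $W=\bigoplus_{i=0}^{d-1}\sigma_i$. Choose a basis $v_i$ of each $\sigma_i^{I_1}$, and put $v_{i+d}=\lambda v_i$. The rule $\beta v_i=v_{i+1}$ makes $W^{I_1}$ a representation of $\langle\wt I,\beta\rangle$. Since $\sigma_{i+2}=\sigma_i\otimes\det^{-\kappa}$, the action of $\beta^2$ extends uniquely so that $W$ is a representation of $\wt K\wt Z$. Following the method of diagrams \cite{Pa04}, we define
\[
\pi(\xi,\lambda)=\big(\cInd_{\wt K\wt Z}^{\wt G}W\big)\big/\big\langle\beta[1,v]-[1,\beta v]:v\in W^{I_1}\big\rangle_{\wt G}.
\]

\begin{prop}\label{ss}
The representation $\pi(\xi,\lambda)$ is admissible, absolutely irreducible and supersingular. Its image under $\bV$ is absolutely irreducible, and inertia acts on it through the orbit of $\xi$. After enlarging $k$, every absolutely irreducible admissible supersingular representation is of this form.
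\end{prop}

\begin{proof}
A non-zero element of the module of relations is a finite sum of terms indexed by edges of the tree, each term being non-zero at both ends of its edge. Its support contains the extremal vertices of this set of edges, so it is not a single vertex. Hence $W$ injects into $\pi(\xi,\lambda)$.

In $\sigma_i$ we have $X^{r_i}wv_i=\pm r_i!\,v_i$, and $\sigma_i=k\llbracket X\rrbracket wv_i$. In $\pi(\xi,\lambda)$ we have $wv_i=Fv_{i-1}$. So the $k\llbracket X\rrbracket[F]$-module $S$ generated by the $v_i$ contains $W$, and therefore generates $\pi(\xi,\lambda)$ under $P$. Moreover $S=\sum_{i=0}^{d-1}S_i$, where $S_i=\bigcup_jk\llbracket X\rrbracket F^jv_{i-j}$ is an increasing union of cyclic modules. Thus $S_i^{N_0}=kv_i$, the sum is direct, and $S$ is small.

So $\pi(\xi,\lambda)$ is small, hence admissible. Proposition \ref{herzig} applies, and since $(r_i)$ has periods $2$ and $d$,
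\[
\frac{a_0-1}{p-1}+\frac{e}{p^d-1}=\frac{a_0-1}{p-1}+\frac{pr_1+r_0}{(p-1)(p^2-1)}=\xi .
\]
Hence $\bV(\pi(\xi,\lambda))$ is absolutely irreducible of dimension $d>1$. As $\bV$ is exact and faithful, $\pi(\xi,\lambda)$ is absolutely irreducible as well.

A principal series $\pi(\tau)$ over $k$ contains $C_c^\infty(\bQ_p,\tau)$ with finite codimension. So $D(\pi(\tau))=k((X))\otimes\tau^*$ with the diagonal action. As $t(\bQ_p^\times)$ is abelian, the constituents of $\bV(\pi(\tau))$ over $\bar k$ are characters. Thus $\pi(\xi,\lambda)$ is supersingular.

Conversely, let $\pi$ be absolutely irreducible, admissible and supersingular. Put $H=\sum_{i=0}^{p-1}u(i)w$. The operator $U=H\beta$ preserves $\pi^{I_1}$. It is nilpotent there, for otherwise Lemma \ref{adj} would make $\pi$ a quotient of a principal series. Let $v\in\pi^{I_1}$ be an eigenvector for $T\cap K$. It generates a quotient of a principal series of $\GL_2(\mathbf F_p)$. Such a principal series has length two, and $H$ sends its generator to a generator of an irreducible subrepresentation \cite[\S3]{Pa04}. So $Hv$ generates an irreducible $K$-representation if $Hv\ne0$, and $v$ does so if $Hv=0$.

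If $U\ne0$ on $\pi^{I_1}$, choose an eigenvector $v'$ with $v=Uv'\ne0$ and $Uv=0$. If $U=0$, then $H=0$, and we let $v$ be any eigenvector. In both cases $v$ and $\beta v$ generate irreducible $K$-representations. As $\beta^2\in\wt Z$, so do all $\beta^iv$, and these representations are the $\sigma_i$ of a weight cycle, say of period $d$. Replace $v$ by an eigenvector of $\beta^d$ in the span of the $\beta^{jd}v$, with eigenvalue $\lambda$. Then $\beta^iv$ still generates a copy of $\sigma_i$, since it is an $I_1$-invariant vector in a sum of such copies. So $v_i\mapsto\beta^iv$ defines a non-zero map $\pi(\xi,\lambda)\to\pi$, which is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Proposition \ref{ss} the map is well defined, and every orbit in $\Xi$ occurs. Since $\bV$ commutes with unramified twists, the map is surjective.

Suppose that $\bV(\pi(\xi,\lambda))\cong\bV(\pi(\xi',\lambda'))$. Shifting indices gives $\pi(p\xi,\lambda)\cong\pi(\xi,\lambda)$, so we may assume $\xi'=\xi$. Write $\lambda'=\lambda\nu^d$. Then $\pi(\xi,\lambda')$ is the twist of $\pi(\xi,\lambda)$ by $\nu^{\val\circ\det}$. So the $d$-dimensional representation $\bV(\pi(\xi,\lambda))$ is isomorphic to its twist by the unramified character with value $\nu$. Taking determinants gives $\nu^d=1$, that is, $\lambda'=\lambda$.
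\end{proof}

\end{document}
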